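\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}{Definition}[section]
\newcommand{\la}{\lambda}
\newcommand{\att}{A^{(2)}_2}
\newcommand{\cQ}{{\cal Q}}
\newcommand{\pf}{\noindent{\it Proof.}~~}
\newcommand{\qed}{\hfill Q.E.D.\medskip}
\newcommand{\rem}{\medskip\noindent{\it Remark}~~}

\begin{document}

\begin{center}
{\Large\bf The Boundary Exponent of the Critical $O(n)$ Model\\[2mm]
from the $A_2^{(2)}$ Transfer Matrix}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove Cardy's prediction for the boundary exponent of the loop $O(n)$
model at Nienhuis' critical point, for every real $1<n\le2$. On the hexagonal
half-plane the boundary two-point function lies between constant multiples of
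$r^{-(6-\kappa)/\kappa}$, where $n=-2\cos(4\pi/\kappa)$ and $3<\kappa\le4$.
The proof reads the largest eigenvalue of the $\att$ transfer matrix, continued
to a large imaginary spectral parameter, as a generating function of boundary
correlations. We identify this eigenvalue with a Bethe ansatz solution at every
finite size and obtain an exact formula for the boundary susceptibility. On both
the dilute and the dense branch, the integrated boundary correlations of all
orders have scaling limits, which are given by a $T$-$Q$ relation.
\end{abstract}

\section{Introduction}

The twisted affine algebra $\att$ underlies the Izergin--Korepin vertex model
\cite{IK}, the dilute $A_L$ face models \cite{WNS} and the solvable $O(n)$ loop
model \cite{N82,N90}. Its representation theory has been developed in order to
compute their correlation functions. For the massive face models, Kojima and
Konno \cite{KK} constructed the Drinfeld realization of the elliptic quantum
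group ${\cal B}_{q,\la}(\att)$ and its vertex operators. One of the problems they
posed is to take the scaling limit of the $L$-operators and apply it to the
massless regime. In that regime the first question about a correlation function
is its exponent.

Consider the loop $O(n)$ model on the hexagonal lattice at Nienhuis' point
$x_c(n)=(2+\sqrt{2-n})^{-1/2}$. Let $G(r)$ be the two-point function of two
points at distance $r$ on the boundary of a half-plane. Cardy \cite{C} predicted
that it decays as $r^{-2h}$, where
\begin{equation}\label{h}
h=\frac{6-\kappa}{2\kappa},\qquad n=-2\cos\frac{4\pi}{\kappa},\qquad
\frac83\le\kappa\le4 .
\end{equation}
The same number appears in the finite-size spectrum of the transfer matrix
\cite{BS}. However, one needs conformal invariance to pass from a spectral gap to
a correlation function in the half-plane.

The exponent is known at $n=1$, which is the Ising model. At $n=0$, the
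self-avoiding walk, the corresponding strip-crossing exponent was obtained
recently in \cite{O1}. For $1\le n\le2$, Duminil-Copin, Glazman, Peled and Spinka
\cite{DGPS} proved the existence of macroscopic loops and power-law lower bounds,
without sharp exponents. The fully packed loops of the square-lattice
random-cluster model are now understood much better \cite{DKLM,O2}, through
their relation to the six-vertex model. No such relation is known on Nienhuis'
line for general $n$.

In this paper we prove that
\[
C^{-1}r^{-2h}\le G(r)\le Cr^{-2h}\qquad(r\ge1)
\]
for every real $1<n\le2$ (Theorem \ref{main}). As far as we know, this is the
first correlation exponent of the model to be determined for a continuum of
values of $n$. It follows from an exact formula for the boundary susceptibility
$\chi_L$ of a half-infinite cylinder of circumference $L$ (Theorem \ref{chi}).
We also show that $\chi_L/L^{1-2h}$ has a positive limit, and that the integrated
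boundary correlations of all orders have scaling limits (Theorem \ref{scal}).
These two theorems hold on the dense branch $4<\kappa<6$ as well.

The method is as follows. By commutativity, the state of a half-infinite
cylinder is an eigenvector of the transfer matrix $T(u)$ for every complex $u$.
We put a row with complex $u$ along the boundary. On a vertical line in the
$u$-plane this row has positive weights, and far along that line it acts as a
weak boundary field. The expansion of the eigenvalue at infinity therefore
consists of boundary correlation functions. Their growth is controlled by the
largest Bethe roots. For $1\le n\le2$ the Bethe equations are monotone, and these
roots can be located precisely.

In the continuum, the reading of a transfer matrix as a boundary field goes back
to \cite{BLZ,FLS}; for $\att$ see \cite{BHK}. Rows were moved to the boundary by
the Yang--Baxter equation in \cite{GM}. Exact strip sums were turned into
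half-plane exponents for bond percolation in \cite{IP,Z}. The Bethe equations
are those of \cite{VR,B,BNW}. Convexity and continuation of the largest
eigenvalue are the classical tools of Yang and Yang \cite{YY}; see also
\cite{DKKMT}. The description of eigenvalues by relations at the inhomogeneities
follows \cite{Hao}. We use two published results without proof: the local
relations of the face weights \cite{N90,MP}, and the crossing estimate of
\cite{DGPS}.

Section 2 defines the model and expresses the eigenvalue through boundary
correlations. Section 3 identifies the eigenvalue with a Bethe solution. The
susceptibility is computed in Section 4 and the scaling limit is taken in
Section 5. Section 6 proves the bounds on $G(r)$, and Section 7 lists what
remains open. Appendix A recalls the functional relations, and Appendix B solves
the Bethe equations at the percolation point.

\section{The $\att$ Loop Model}

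In this section we set up the transfer matrix and derive the identity on which
the rest of the paper depends.

\subsection{Notations}

Let $\pi/6\le\la\le\pi/3$ and put
\[
n=-2\cos4\la,\qquad x=\frac1{2\cos\la},\qquad \phi=\pi-4\la,\qquad
\sigma=\frac{3\la}{\pi},\qquad h=1-\sigma .
\]
Then $n=2\cos\phi\in[1,2]$, and $h$ and $n$ are given by the formulae (\ref{h})
with $\kappa=2\pi/(\pi-2\la)$. We have $x^{-2}=2\pm\sqrt{2-n}$. The upper sign
holds for $\la\le\pi/4$, the dilute branch $x=x_c(n)$. The lower sign holds for
$\la\ge\pi/4$, the dense branch. We write $f\asymp g$ if $f/g$ is bounded above
and below by positive constants depending only on $\la$. We also set
\[
y(u)=\sin u\,\sin(3\la-u),\qquad c=\sin2\la\,\sin3\la\ge0 .
\]

A tile is a unit square with disjoint strands joining midpoints of its sides.
The nine tiles have the following weights, which are $c$ times those of
\cite{MP}.
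\[
\begin{array}{ll}
\mbox{no strand} & \rho_1=c+y(u),\\
\mbox{one arc, left--top or bottom--right} & \rho_2=\rho_3=\sin2\la\,\sin(3\la-u),\\
\mbox{one arc, left--bottom or top--right} & \rho_4=\rho_5=\sin2\la\,\sin u,\\
\mbox{one straight strand} & \rho_6=\rho_7=y(u),\\
\mbox{two arcs, left--top and bottom--right} & \rho_8=\sin(2\la-u)\sin(3\la-u),\\
\mbox{two arcs, left--bottom and top--right} & \rho_9=\sin u\,\sin(u-\la).
\end{array}
\]
Strands must match along common sides, and every closed loop has weight $n$.
For $\la\le u\le2\la$ all weights are non-negative and $\rho_1,\dots,\rho_7$ are
positive.

At $u=\la$ we have $\rho_9=0$. Cut each square along its SW--NE diagonal. The
weight of a tile is then $\rho_1$ times a factor $x$ for each visited triangle.
This is the $O(n)$ model on the hexagonal lattice, with weight
$x^{\#\rm vertices}\,n^{\#\rm loops}$.

\subsection{Transfer matrix}

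A link pattern is a family of disjoint arcs in a disc, up to isotopy, whose ends
are among $L$ marked boundary points. We picture the disc as a cylinder closed
at the top. The empty pattern is denoted by $\emptyset$.

\begin{df}{\bf (Transfer matrix)}
Let $\xi_1,\dots,\xi_L$ be real and put $u_l=u-i\xi_l$. The operator $T(u)$ acts
on the span of the link patterns by attaching a ring of $L$ tiles at the bottom,
with spectral parameters $u_1,\dots,u_L$. We set
$\hat T(u)=T(u)/\prod_l y(u_l)$.
\end{df}

The next statement is standard \cite{MP}. Its derivation is recalled in
Appendix A.

\begin{prop}\label{func}
The operators $T(u)$ commute. The function $\hat T(u)$ is $\pi$-periodic, is
bounded as ${\rm Im}\,u\to\pm\infty$, and tends to $(1+n)\,{\rm id}$ as
$u\to+i\infty$. For $\la<\pi/3$ and $u=i\xi_j$,
\begin{align}
T(u)T(u+2\la)&=\prod_l\sin(3\la-u_l)\sin(2\la+u_l)\cdot T(u+\la),\label{F}\\
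T(u)T(u+3\la)&=\prod_l\rho_8(u_l)\rho_8(-u_l)\cdot{\rm id}.\label{I}
\end{align}
\end{prop}

Unless inhomogeneities are mentioned, we take all $\xi_l=0$.

\subsection{Boundary correlation functions}

For $\la\le u\le2\la$ the matrix $T(u)$ is primitive. Indeed, an arc with only
vacant points under it can be created or closed up by one ring, while the other
strands go straight. Moreover the entry from $\emptyset$ to $\emptyset$ is
positive. By commutativity, these matrices share one Perron--Frobenius vector
$\Psi$, which we normalize by $\Psi(\emptyset)=1$. For all complex $u$,
\[
T(u)\Psi=\Lambda(u)\Psi .
\]
The number $\Psi(\alpha)$ is the limit, as the height of the cylinder tends to
infinity, of the partition function with boundary connectivity $\alpha$ divided
by that with empty boundary. It is the same for all $u\in[\la,2\la]$.

Suppose that $\alpha$ has $|\alpha|=2k>0$ endpoints. There are two ways of
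joining neighbouring endpoints in pairs along the boundary. Let
$\ell_\pm(\alpha)$ be the numbers of loops so obtained.

\begin{df}{\bf (Boundary correlations)}
For $1\le r\le L-1$ let $G_L(r)=\Psi(\alpha)$, where $\alpha$ is a single arc
from a point $a$ to $a+r$. We put
\[
\chi_L=\sum_{r=1}^{L-1}G_L(r),\qquad
M_k(L)=\sum_{|\alpha|=2k}\bigl(n^{\ell_+(\alpha)}+n^{\ell_-(\alpha)}\bigr)\Psi(\alpha).
\]
The half-plane function $G(r)$ is the limit of the same ratio as $G_L(r)$, for
$u=\la$, in rectangles exhausting the upper half-plane.
\end{df}

Note that $G_L(r)=G_L(L-r)$ and $M_1(L)=nL\chi_L$. The existence of $G(r)$ on the
dilute branch is shown in Section 6.

\begin{prop}\label{row}
With $y=y(u)$, there are integers $0\le e_\pm(\alpha)\le L$ such that
\begin{equation}\label{rowid}
\frac{\Lambda(u)}{y^L}=n+\Bigl(1+\frac cy\Bigr)^L
+\sum_{k\ge1}\Bigl(\frac{\sin^22\la}{y}\Bigr)^k\sum_{|\alpha|=2k}\sum_\pm
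\Bigl(1+\frac cy\Bigr)^{e_\pm(\alpha)}n^{\ell_\pm(\alpha)}\Psi(\alpha).
\end{equation}
\end{prop}

\pf The eigenvalue $\Lambda(u)$ is the $\emptyset$-component of $T(u)\Psi$, so the
bottom of the added ring is vacant. If $\alpha=\emptyset$, the ring is empty or
carries one horizontal loop. This gives $(c+y)^L+ny^L$. If $|\alpha|=2k$, the
ring joins the endpoints in one of the two ways above. Each of its $k$ arcs has
two end tiles, of total weight $\rho_2\rho_5=y\sin^22\la$. Each other tile has
weight $y$ if it carries a strand and $c+y$ if it is empty. Let $e_\pm(\alpha)$
be the number of empty tiles. \qed

\section{Bethe Ansatz for the Largest Eigenvalue}

In this section we compute $\Lambda(u)$ for $\pi/6\le\la<\pi/3$. We do not
construct Bethe vectors, and we make no assumption on completeness.

\subsection{Real solutions}

For $0<a<\pi$ put $\theta_a(v)=2\arctan(\cot a\,\tanh v)$. Then
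\[
e^{i\theta_a(v)}=\frac{\sin(a+iv)}{\sin(a-iv)},\qquad
\theta_a'(v)=\frac{2\sin2a}{\cosh2v-\cos2a},\qquad\theta_a(\infty)=\pi-2a .
\]
Set $\theta=\theta_\la$ and $\Theta=\theta_\la-\theta_{2\la}$. For
$\pi/6\le\la\le\pi/3$ we have $\sin4\la\le\sin2\la$ and $\cos4\la\le\cos2\la$, not
both with equality. Hence $\theta'>0$ and $\Theta'>0$. The functions
\[
\bar\theta=\pi-2\la-\theta,\qquad\bar\Theta=2\la-\Theta
\]
are positive, strictly decreasing, and at most $Ce^{-2v}$ on the real line.
For $\la<\pi/3$ we also have
\[
\epsilon:=\pi-2\la-|\phi|>0 .
\]
Put $I_j=j-(L+1)/2$. The Bethe equations are
\begin{equation}\label{BE}
Z(v_j)=2\pi I_j+\phi\quad(1\le j\le L),\qquad
Z(v)=\sum_l\theta(v-\xi_l)+\sum_k\Theta(v-v_k).
\end{equation}

\begin{lem}\label{exist}
The system (\ref{BE}) has exactly one real solution. It satisfies
$v_1<\dots<v_L$ and is real analytic in $(\la,\xi)$.
\end{lem}

\pf The solutions are the critical points of
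\[
S=\sum_{j,l}\int_0^{v_j-\xi_l}\theta+\sum_{j<k}\int_0^{v_j-v_k}\Theta
-\sum_j(2\pi I_j+\phi)v_j ,
\]
whose Hessian is positive definite. We have
$2\sum_jI_jv_j=\sum_{j<k}(v_k-v_j)$ and
$\sum_{j<k}|v_j-v_k|\le(L-1)\sum_j|v_j|$. Therefore
\[
S\ge(\pi-2\la)\Bigl(L\sum_j|v_j|-\sum_{j<k}|v_j-v_k|\Bigr)-|\phi|\sum_j|v_j|-C
\ge\epsilon\sum_j|v_j|-C .
\]
So $S$ has a unique critical point. It is analytic by the implicit function
theorem. The roots are ordered because $Z$ is increasing. \qed

Let $\xi=0$, and add the equations (\ref{BE}) for the $m$ largest roots, or for
the $m$ smallest. The terms $\Theta$ within the group cancel, and we obtain
\begin{align}
\sum_{j>L-m}\Bigl(L\bar\theta(v_j)+\sum_{k\le L-m}\bar\Theta(v_j-v_k)\Bigr)
&=m\bigl(m(\pi-2\la)-\phi\bigr),\label{top}\\
\sum_{j\le m}\Bigl(L\bar\theta(-v_j)+\sum_{k>m}\bar\Theta(v_k-v_j)\Bigr)
&=m\bigl(m(\pi-2\la)+\phi\bigr).\label{bot}
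\end{align}

\begin{df}{\bf (Bethe function)}
Put $Q(u)=\prod_j\sin(u-iv_j)$ and $D(u)=\prod_l\sin(u_l-2\la)/\sin u_l$. We
define $t=t_1+t_2+t_3$ by
\begin{gather*}
t_1(u)=e^{i\phi}D(u)\frac{Q(u+\la)}{Q(u-\la)},\qquad
t_2(u)=\frac{Q(u)Q(u-3\la)}{Q(u-\la)Q(u-2\la)},\\
t_3(u)=\frac{e^{-i\phi}}{D(u-\la)}\,\frac{Q(u-4\la)}{Q(u-2\la)} .
\end{gather*}
\end{df}

The residues at $u=\la+iv_j$ and at $u=2\la+iv_j$ cancel exactly when
\begin{equation}\label{mult}
(-1)^Le^{i\phi}e^{-iZ(v_j)}=-1 ,
\end{equation}
and this follows from (\ref{BE}). Thus the poles of $t$ are at $i\xi_l$ and
$i\xi_l+3\la$ modulo $\pi$. Also $t\to1+2\cos\phi=1+n$ as $u\to+i\infty$.

\subsection{Separation of the inhomogeneities}

\begin{prop}\label{eig}
For $\xi=0$ and $\la<u<2\la$, the number $t(u)$ is an eigenvalue of $\hat T(u)$.
\end{prop}

\pf By continuity we may assume $\la\ne\pi/4$. Take $\xi_l=lR$. We prove the
statement for large $R$ and then continue it to $R=0$.

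{\it Step 1: a closed system.} Consider functions of the form
\[
f(u)=1+n+\sum_l\Bigl(A_l\,(\cot u_l+i)+B_l\,(\cot(u_l-3\la)+i)\Bigr),
\]
and the $2L$ equations
\begin{equation}\label{sys}
A_j\,f(i\xi_j+2\la)=a_j\,f(i\xi_j+\la),\qquad A_jB_j=b_j
\end{equation}
for the $2L$ unknowns $A_l,B_l$. Here
\[
a_j=\lim_{u\to i\xi_j}\frac{u_jD(u)}{D(u+\la)},\qquad
b_j=\lim_{u\to i\xi_j}\frac{u_j^2D(u)}{D(u+2\la)} .
\]
Put the commuting matrices $\hat T(u)$ in triangular form. By Proposition
\ref{func}, each diagonal entry has the form $f$. It solves (\ref{sys}), because
these are the equations (\ref{F}) and (\ref{I}) divided by the factors $y$.

The Bethe function also has the form $f$. It satisfies the identities
\begin{gather*}
t_1(u)\,(t_2+t_3)(u+2\la)=\frac{D(u)}{D(u+\la)}\,(t_1+t_2)(u+\la),\\
t_1(u)\,t_3(u+3\la)=\frac{D(u)}{D(u+2\la)} .
\end{gather*}
Suppose that no $Q(i\xi_j)$ vanishes. Then $t_1(i\xi_j+2\la)=t_3(i\xi_j+\la)=0$.
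The pole of $t$ at $i\xi_j$ comes from $t_1$ alone, and the pole at $i\xi_j+3\la$
from $t_3$ alone. Hence $t$ solves (\ref{sys}).

{\it Step 2: local uniqueness.} As $R\to\infty$ the coefficients of the
polynomial system (\ref{sys}) converge. We have $a_j\to\sin2\la$ and
$b_j\to-\sin^22\la$, and $f(i\xi_j+s)$ becomes
\[
f_j(s)=1+n+2i\sum_{l>j}(A_l+B_l)+A_j(\cot s+i)+B_j(\cot(s-3\la)+i).
\]
The limiting system has the solution
\begin{equation}\label{vac}
A_j=-B_j=\sin2\la\qquad(1\le j\le L),
\end{equation}
for which $f_j(\la)=f_j(2\la)=2+n+2\cos2\la$. Linearize at this point. The second
equation gives $\dot B_j=\dot A_j$, and hence
$\dot f_j(2\la)-\dot f_j(\la)=-2\dot A_j/\sin2\la$. The first equation becomes
$(n+2\cos2\la)\dot A_j=0$. Since
$n+2\cos2\la=4\sin\la\sin3\la\ne0$, the Jacobian is invertible. Thus there is a
neighbourhood of (\ref{vac}) in which (\ref{sys}) has at most one solution, for
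all large $R$.

{\it Step 3: both solutions tend to (\ref{vac}).} The residues of $\hat T$ are
commuting matrices, and they converge as $R\to\infty$. In the residues at
$i\xi_j$ and $i\xi_j+3\la$, a tile with one arc in a column $l\ne j$ has
normalized weight tending to zero. A ring contains an even number of tiles with
one arc, so in the limit it contains none. If its bottom is vacant, the ring is
then empty or a horizontal loop, and the loop has weight zero in column $j$.
Hence taking the $\emptyset$-component is a left eigenvector of all the limiting
residues, with eigenvalues $\pm c/\sin3\la=\pm\sin2\la$. Triangularize by unitary
matrices and use compactness of the unitary group. It follows that, for all
large $R$, some diagonal entry of $\hat T$ has residues as close to (\ref{vac})
as we wish.

In the variables $d_j=v_j-\xi_j$, the equations (\ref{BE}) converge with their
derivatives, locally uniformly, to $\theta(d_j)=\phi$. This equation has a simple
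solution $d$, because $\epsilon>0$, and $d\ne0$ because $\phi\ne0$. By the
implicit function theorem and Lemma \ref{exist}, $v_j-\xi_j\to d$. In particular
$Q(i\xi_j)\ne0$ for large $R$. In the residue of $t_1$ at $i\xi_j$, the two
factors with a given index $l\ne j$ have product tending to $1$. So
\[
A_j\to e^{i\phi}\sin2\la\,\frac{\sin(\la-id)}{\sin(\la+id)}=\sin2\la ,
\]
and $B_j=b_j/A_j\to-\sin2\la$.

{\it Step 4: continuation.} By Steps 1--3, $t$ is a diagonal entry of $\hat T$
for all large $R$. For fixed $u\in(\la,2\la)$, the function
$\det(t(u)-\hat T(u))$ is real analytic in $R\in{\mathbb R}$ by Lemma \ref{exist}.
It therefore vanishes at $R=0$. \qed

\subsection{Identification with the Perron--Frobenius eigenvalue}

\begin{thm}\label{PF}
For $\pi/6\le\la<\pi/3$ and every $L$, we have $\Lambda(u)=y(u)^L\,t(u)$.
\end{thm}

\pf Fix $1<\tau<2$ and put $u=\tau\la$. By Proposition \ref{eig}, $y^Lt(u)$ is
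an eigenvalue of $T(u)$ that depends continuously on $\la$. Appendix B shows that,
as $\la\uparrow\pi/3$, it tends to the Perron--Frobenius eigenvalue at
$\la=\pi/3$. The Perron--Frobenius eigenvalue is simple on the whole interval
$[\pi/6,\pi/3]$. Hence the set of $\la$ where the two agree is open and closed,
and it is not empty. This proves the formula for $\la<u<2\la$. It extends to all
$u$ by analyticity. \qed

\section{The Boundary Susceptibility}

We now compare the two expressions for $\Lambda$ on the line
${\rm Re}\,u=3\la/2$. Put
\[
u=\frac{3\la}2+iv,\qquad z=e^{-2v},\qquad q=e^{i\la},\qquad
\cQ_L(z)=\prod_j(1-ze^{2v_j}).
\]
Then $y=\frac14(z+z^{-1})-\frac12\cos3\la>0$, and $e^{i\phi}=-q^{-4}$. The Bethe
function takes the form
\begin{equation}\label{tz}
\begin{split}
t={}&e^{i\phi}\Bigl(\frac{1-q^{-1}z}{1-q^3z}\Bigr)^L\frac{\cQ_L(q^5z)}{\cQ_L(qz)}
+\frac{\cQ_L(q^3z)\cQ_L(q^{-3}z)}{\cQ_L(qz)\cQ_L(q^{-1}z)}\\
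&+e^{-i\phi}\Bigl(\frac{1-qz}{1-q^{-3}z}\Bigr)^L\frac{\cQ_L(q^{-5}z)}{\cQ_L(q^{-1}z)} .
\end{split}
\end{equation}

\begin{thm}\label{chi}
Let $\pi/6\le\la<\pi/3$, and let $v_1,\dots,v_L$ be the real solution of
(\ref{BE}) with $\xi=0$. Then
\begin{equation}\label{chiL}
\chi_L=\frac{1}{n\cos\la}\Bigl(\frac1L\sum_{j=1}^Le^{2v_j}-\frac{\sin3\la}{\sin\la}\Bigr).
\end{equation}
\end{thm}

\pf Let $z\to0$, so that $1/y=4z+O(z^2)$. From (\ref{tz}) we find
\[
t=1+n+4z\Bigl(2\sin\la\,\sin2\la\sum_je^{2v_j}-cL\Bigr)+O(z^2).
\]
From (\ref{rowid}) we find
\[
\Lambda/y^L=1+n+4z\bigl(cL+nL\chi_L\sin^22\la\bigr)+O(z^2).
\]
These are equal by Theorem \ref{PF}. \qed

\rem For $L=1$ the root satisfies $e^{2v_1}=\sin3\la/\sin\la$, so that
$\chi_1=0$. As $\la\uparrow\pi/3$, the roots found in Appendix B give
$\sum_je^{2v_j}\to L(L-1)/2$ and $\chi_L\to L-1$. This agrees with the value
$G_L(r)=1$ for percolation.

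\section{Scaling Limit}

In this section $\pi/6<\la<\pi/3$, so that $2\sigma>1$. The sum in (\ref{chiL}) is
then dominated by the largest roots, and we determine their position.

\subsection{The largest roots}

Put
\[
\varrho(v)=\frac1{\sqrt3\,\la}\,\frac{\sinh(2\pi v/3\la)}{\sinh(\pi v/\la)},
\qquad p(v)=\int_v^\infty\varrho .
\]
Then $\varrho$ is an even probability density. We have
$p(v)\le Ce^{-v/\sigma}$ for all $v$, and $p(v)\sim\gamma e^{-v/\sigma}$ as
$v\to\infty$, where $\gamma=\sqrt3/\pi$.

\begin{lem}\label{count}
For all real $v$, we have $|\#\{j:v_j>v\}-Lp(v)|\le2$.
\end{lem}

\pf Let $\nu(v)=\#\{j:v_j\le v\}-L/2$. The function $Z$ increases from $-L\pi$ to
$L\pi$, so (\ref{BE}) gives $|Z-2\pi\nu|\le\pi+|\phi|$. Integration by parts gives
$Z=L\theta+\Theta'*\nu$, where the two boundary terms cancel.

The Fourier transforms of $\theta_a'$ and $\varrho$ are
\[
2\pi\,\frac{\sinh((\pi/2-a)k)}{\sinh(\pi k/2)}\qquad\mbox{and}\qquad
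\frac1{2\cosh\la k-1}.
\]
Hence $2\pi\varrho-\Theta'*\varrho=\theta'$. It follows that the odd function
$F=\frac12-p$ satisfies $2\pi F-\Theta'*F=\theta$. The bounded function
$E=\nu-LF$ therefore satisfies $|2\pi E-\Theta'*E|\le\pi+|\phi|$. Since
$\|\Theta'\|_1=4\la$, we get
\[
\|E\|_\infty\le\frac{\pi+|\phi|}{2\pi-4\la}\le2 .
\]
\qed

We number the roots from the top and recentre them:
\[
w_j^{(L)}=v_{L+1-j}-\sigma\log L .
\]

\begin{prop}\label{edge}
We have $\exp(2w_j^{(L)})\le Cj^{-2\sigma}$, uniformly in $L$ and $j\le L$. For
each $j$ the limit $w_j=\lim_Lw_j^{(L)}$ exists. The sequence $(w_j)$ is the
unique real solution of
\begin{equation}\label{lim}
\sum_{k\ge1}\bar\Theta(w_j-w_k)=(2j-1)\pi-\phi,\qquad
\sup_j|j-\gamma e^{-w_j/\sigma}|<\infty .
\end{equation}
\end{prop}

\pf By Lemma \ref{count},
\begin{equation}\label{pos}
|j-Lp(v_{L+1-j})|\le3 .
\end{equation}
This gives the upper bound for $j\ge4$. It also gives a lower bound on each
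$w_j^{(L)}$ that is independent of $L$.

For $m=3,2,1$ in turn we use (\ref{top}). Its right side is at least $\epsilon$,
so
\[
\epsilon\le Cm\,e^{-2w_m^{(L)}}\Bigl(L^{1-2\sigma}+\sum_{k>m}e^{2w_k^{(L)}}\Bigr).
\]
The bracket is bounded by the cases already treated, because $2\sigma>1$. Hence
$w_m^{(L)}\le C$.

The equation (\ref{BE}) for $v_{L+1-j}$ can be written as
\[
L\bar\theta(v_{L+1-j})+\sum_k\bar\Theta\bigl(w_j^{(L)}-w_k^{(L)}\bigr)=(2j-1)\pi-\phi .
\]
For fixed $j$ the first term is $O(L^{1-2\sigma})$, and the $k$-th term of the
sum is $O(k^{-2\sigma})$. By dominated convergence and (\ref{pos}), every
subsequential limit solves (\ref{lim}).

It remains to prove uniqueness. Let $w$ and $w'$ be different solutions. The
second condition in (\ref{lim}) gives $w_k-w_k'\to0$. After exchanging $w$ and
$w'$ if necessary, $w_k-w_k'$ has a positive maximum at some index $j$. Then
$w_j-w_k\ge w_j'-w_k'$ for all $k$, with strict inequality for large $k$. Since
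$\bar\Theta$ is strictly decreasing, the $j$-th equation cannot hold for both
solutions. \qed

\subsection{Integrated correlation functions}

Define the entire function $\cQ(z)=\prod_{j\ge1}(1-ze^{2w_j})$, and put
\begin{equation}\label{TQ}
{\cal T}(z)=e^{i\phi}\frac{\cQ(q^5z)}{\cQ(qz)}
+\frac{\cQ(q^3z)\cQ(q^{-3}z)}{\cQ(qz)\cQ(q^{-1}z)}
+e^{-i\phi}\frac{\cQ(q^{-5}z)}{\cQ(q^{-1}z)} .
\end{equation}

\begin{thm}\label{scal}
Let $\pi/6<\la<\pi/3$. Then
\begin{equation}\label{amp}
\lim_{L\to\infty}\frac{\chi_L}{L^{1-2h}}=\frac1{n\cos\la}\sum_{j\ge1}e^{2w_j}\in(0,\infty).
\end{equation}
More generally, the limit ${\cal M}_k=\lim_LL^{-2k(1-h)}M_k(L)$ exists for every
$k\ge1$. The function ${\cal T}$ is entire, and
\[
{\cal T}(z)=1+n+\sum_{k\ge1}{\cal M}_k\,(4z\sin^22\la)^k .
\]
\end{thm}

\pf Formula (\ref{amp}) follows from Theorem \ref{chi} and Proposition
\ref{edge}, since $2\sigma-1=1-2h$.

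The same proposition shows that $\cQ_L(zL^{-2\sigma})\to\cQ(z)$ locally
uniformly. Fix $z>0$ and choose $v>0$ so that $1/y=4zL^{-2\sigma}$. The two
explicit $L$-th powers in (\ref{tz}) tend to $1$. Hence $t\to{\cal T}(z)$. Put
\[
P_L(z)=1+n+\sum_kL^{-2k\sigma}M_k(L)\,(4z\sin^22\la)^k .
\]
By (\ref{rowid}) and Theorem \ref{PF}, we have
$P_L(z)\le t\le(1+c/y)^LP_L(z)$. Also $(1+c/y)^L\to1$. Thus
$P_L(z)\to{\cal T}(z)$ for all $z>0$. The polynomials $P_L$ have non-negative
coefficients, so they are locally bounded on ${\mathbb C}$. By Vitali's theorem
they converge locally uniformly, and so do their coefficients. \qed

\rem For given $1<n<2$, the exponent $1-2h$ is less than $1/2$ on the dilute
branch and greater than $1/2$ on the dense branch. The two branches therefore
have different critical behaviour. Relations of the form (\ref{TQ}) occur for
third order differential operators in \cite{DT}. For a related use of
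monotonicity in exact quantization conditions, see \cite{A}.

\section{The Two-Point Function}

In this section $\pi/6<\la\le\pi/4$ and $u=\la$, so that $nx^2\le1$. We deduce
pointwise bounds from (\ref{amp}).

\subsection{Spin representation}

The corners of the tiles, joined by the sides and the SW--NE diagonals, form a
triangular lattice. The boundary of the model is the line of height $0$. We
extend the lattice below this line. On a cylinder we keep finitely many rings on
each side of it, and contract each of the two end circles to one vertex.

We give a configuration $s$ of signs on the vertices the weight
$n^{k(s)}x^{e(s)}$. Here $k(s)$ is the number of clusters of constant sign, and
$e(s)$ is the number of edges whose ends have different signs. In the plane, $s$
is constant outside a finite set. The interfaces of $s$ form a loop
configuration with $k(s)-1$ loops and $e(s)$ vertices.

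The next lemma is due to \cite{DGPS} in the plane. We repeat the short argument
because we also need it on the cylinder.

\begin{lem}\label{fkg}
The weight is log-supermodular in $s$.
\end{lem}

\pf It suffices to vary the signs at two vertices $a$ and $b$. For a function
$f$, write $\Delta f=f(++)+f(--)-f(+-)-f(-+)$.

The number of plus clusters is the number of components of the spanning subgraph
formed by the plus--plus edges, minus the number of minus vertices. The number of
components is a supermodular function of the edge set. The edge set for $(--)$ is
the intersection of those for $(+-)$ and $(-+)$. The edge set for $(++)$ is their
union, together with $ab$ if $a$ and $b$ are adjacent. This extra edge lowers the
count by at most one, and it does not lower it if $a$ and $b$ have a common plus
neighbour. The same holds for the minus clusters.

Adjacent vertices always have a common neighbour. Hence $\Delta k\ge-1$ and
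$\Delta e\le-2$ if $a$ and $b$ are adjacent. Otherwise $\Delta k\ge0$ and
$\Delta e=0$. In both cases $n^{\Delta k}x^{\Delta e}\ge1$. \qed

Consequently the FKG inequality holds, conditional laws increase with the
boundary condition, and marginals are log-supermodular.

We use the following result (\cite{DGPS}, Theorems 1 and 5 and the box-crossing
estimate stated after Theorem 5). Let $1\le n\le2$ and $x=x_c(n)$. Take a lattice
parallelogram of fixed aspect ratio, and enlarge it on all sides by a fixed
fraction of its size. Under any boundary condition outside the enlarged
parallelogram, the smaller one is crossed in a given direction by a plus path
with probability at least $\delta>0$. The constant $\delta$ does not depend on
the size.

Let $J=\{1,\dots,r\}\times\{0\}$, and let $V$ be a finite set of vertices of
positive height. Let $Z_V^\pm$ be the total weight of the configurations that
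have sign $\pm$ on $J$, are arbitrary on $V$, and are plus elsewhere. We put
\[
g_r(V)=\frac{Z_V^-}{n\,x^{2r+1}Z_V^+} .
\]
If $J$ is minus, an interface of $2r+1$ vertices passes below $J$ and closes up a
path above the line. So $g_r(V)$ is the two-point function of the region $V$.

By Lemma \ref{fkg}, $g_r(V)$ increases with $V$. In particular the limit $G(r)$
exists in $(0,\infty]$. On the cylinder, $G_L(r)$ is the limit of $g_r(V)$ when
$V$ consists of all vertices of positive height and the height tends to infinity.

\subsection{Comparison of the cylinder and the half-plane}

\begin{lem}\label{comp}
We have $G_L(r)\asymp G(r)$ for $L\ge10r$. Moreover $G_L(r)$ is non-increasing for
$1\le r\le L/2$.
\end{lem}

\pf Let $V_r=[-3r,4r]\times[1,3r]$. We claim that, for every $V\supset V_r$, in
the plane or on a cylinder with $L\ge10r$,
\begin{equation}\label{box}
g_r(V_r)\le g_r(V)\le\delta^{-3}g_r(V_r).
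\end{equation}
The number $g_r(V_r)$ is the same in both geometries, so this gives the first
assertion.

The left inequality is monotonicity. For the right one, consider the probability
measure with partition function $Z_V^-$. We ask for vertical plus crossings of
$[-2r,-r]\times[0,2r]$ and $[2r,3r]\times[0,2r]$, and a horizontal plus crossing
of $[-2r,3r]\times[r,2r]$. These rectangles, enlarged by $r/2$, do not meet $J$.
Compare with the minus boundary condition outside each enlarged rectangle. The
fixed plus signs at height at most $0$ only help. So each crossing has
probability at least $\delta$, and by FKG all three occur with probability at
least $\delta^3$.

On this event a plus path in $V_r$ joins the line of height $0$ to itself around
$J$. Take the outermost such path, and let $U\subset V_r$ be the set of vertices
of positive height that it encloses. The event that $U$ is a given set depends
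only on the signs outside $U\cup J$. On that event, all neighbours of $U\cup J$
lie in one plus cluster. Let $Z_V^\pm[U]$ be the corresponding restricted sums.
Then $Z_V^-[U]=nx^{2r+1}g_r(U)Z_V^+[U]$, and hence
\[
\delta^3Z_V^-\le\sum_UZ_V^-[U]\le nx^{2r+1}g_r(V_r)\,Z_V^+ .
\]
This proves (\ref{box}).

For the second assertion, apply log-supermodularity of the marginal on the line
of height $0$ to the intervals $\{1,\dots,r\}$ and $\{2,\dots,r+1\}$. This gives
\[
G_L(r+1)\,G_L(r-1)\ge G_L(r)^2\qquad(2\le r\le L-2).
\]
Thus $\log G_L$ is convex on $[1,L-1]$. It is also symmetric about $L/2$, so it
is non-increasing up to $L/2$. \qed

\begin{thm}\label{main}
Let $1<n\le2$ and $x=x_c(n)$. Define $\kappa\in(3,4]$ by $n=-2\cos(4\pi/\kappa)$.
The boundary two-point function of the hexagonal half-plane satisfies
\[
G(r)\asymp r^{-(6-\kappa)/\kappa}\qquad(r\ge1).
\]
The same estimate holds for $G_L(r)$, uniformly in $L\ge10r$.
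\end{thm}

\pf Take $L=10N$. By the symmetry and monotonicity of $G_L$,
\[
\sum_{r\le N}G_L(r)\le\chi_L\le10\sum_{r\le N}G_L(r).
\]
Lemma \ref{comp} and (\ref{amp}) therefore give
\begin{equation}\label{sum}
\sum_{r\le N}G(r)\asymp N^{1-2h}.
\end{equation}
Lemma \ref{comp} with $L=10r'$ also gives $G(r')\le CG(r)$ for $r\le r'$.

It follows that $NG(N)\le C\sum_{r\le N}G(r)\le C'N^{1-2h}$. This is the upper
bound. Since $1-2h>0$, (\ref{sum}) allows us to fix an integer $K$ such that
\[
\sum_{N<r\le KN}G(r)\ge N^{1-2h}\qquad\mbox{for all }N .
\]
The left side is at most $CKN\,G(N)$. This is the lower bound. The statement for
$G_L$ follows from Lemma \ref{comp}. \qed

\rem At $n=2$ we get $G(r)\asymp r^{-1/2}$, with no logarithmic correction. Since
$\Psi$ does not depend on $u$, the estimate for $G_L(r)$ also holds for the
square-lattice $O(n)$ model with any $\la\le u\le2\la$. This includes the
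isotropic point $u=3\la/2$.

\section{Discussion}

The largest eigenvalue of the $\att$ transfer matrix generates the integrated
boundary correlation functions of the $O(n)$ model. We have computed its scaling
limit, and from it the boundary exponent for all $1<n\le2$. No conformal
invariance was assumed, and none has been proved. The following questions are not
settled by our argument.

\begin{itemize}
\item[(i)] The pointwise estimate holds only up to constants. One expects
$r^{2h}G(r)$ to converge. On the dense branch we have only the integrated
statement, because Lemma \ref{fkg} needs $nx^2\le1$.

\item[(ii)] For $0\le n<1$ on the dilute branch, $\Theta$ is not monotone and
Lemma \ref{fkg} is not available. In that range $h$ should appear in the
correction to the finite limit of $\chi_L$.

\item[(iii)] The exponents of several boundary legs, and the bulk exponents in
the plane, seem to require information on eigenvectors. The off-diagonal entries
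of the $L$-operator, or the half currents of \cite{KK} in the massless limit,
are natural tools for this.

\item[(iv)] We expect $\cQ$ to be a spectral determinant of the third order
operator in \cite{DT}. This would give the amplitude (\ref{amp}) in closed form.
\end{itemize}

\appendix

\section{Functional Relations}

We recall how Proposition \ref{func} follows from the local relations in
\cite[Section 4]{MP}. Commutativity follows from the Yang--Baxter and inversion
relations for $\la<\pi/3$, and by continuity at $\la=\pi/3$.

A tile with one arc changes the occupation of the horizontal edge, so a ring has
an even number of such tiles. This gives periodicity. Each $\rho_i/y$ is bounded
as ${\rm Im}\,u\to\pm\infty$. As $u\to+i\infty$, the ratios $\rho_i/y$ tend to
\[
1,\ 0,\ 0,\ 0,\ 0,\ 1,\ 1,\ -e^{2i\la},\ -e^{-2i\la}.
\]
Thus the ring either acts as the identity or carries a closed horizontal strand.
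That strand passes over the vertical ones by the Kauffman bracket rule with loop
weight $n$. It can be shrunk across the disc by the second Reidemeister move, and
so contributes the factor $n$.

For (\ref{F}), let $u=i\xi_j$, and place the ring $u$ below the ring $u+2\la$. In
column $j$ the lower face is $c$ times a pair of possibly vacant arcs. The upper
face is $\rho_1(2\la)$ times two triangles, each of weight $1$ if empty and $x$ if
visited. One triangle is thereby attached to the two horizontal edges on the left
of column $j$. The push-through relation moves it across column $l$, and replaces
the faces $u_l$ and $u_l+2\la$ by
\[
\sin(3\la-u_l)\sin(2\la+u_l)\times(\mbox{the face }u_l+\la).
\]
After a full turn the two triangles form the face $\la$. Since
$\rho_1(\la)=\rho_1(2\la)$, this gives (\ref{F}).

For (\ref{I}), the face $3\la$ is $c$ times a possibly vacant cap and cup.
Pushing the cap across column $l$ removes both faces and produces the factor
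$\rho_8(u_l)\rho_8(-u_l)$. Column $j$ contributes $c^2=\rho_8(0)^2$.

\section{The Percolation Point}

We prove the limit used in Theorem \ref{PF}. At $\la=\pi/3$ write
\[
s=\sin u,\qquad p_\pm=\sin u\pm\frac{\sqrt3}2,\qquad \eta=(-1)^L .
\]
A superscript $\pm$ denotes the shift $u\to u\pm\pi/3$.

{\it The eigenvalue.} Here $n=x=1$. By taking symmetric differences, every even
set of boundary points is the set of endpoints of the same number of hexagonal
configurations. Hence the sum of $\Psi(\alpha)$ over the patterns with a given
even set of endpoints is $1$. Summing over the boundary ring as in Proposition
\ref{row}, we obtain
\begin{equation}\label{perc}
\Lambda(u)={\rm tr}\begin{pmatrix}\rho_1&\rho_5\\ \rho_2&\rho_7\end{pmatrix}^L
=s^L(p_+^L+p_-^L).
\end{equation}
Since $y=s^2$, we must show that $t\to(p_+^L+p_-^L)/s^L$.

{\it The roots.} Let $\la\uparrow\pi/3$ along a sequence on which the roots
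converge in $[-\infty,\infty]$. For $m=1$ the right side of (\ref{bot}) tends to
$0$, so $v_1\to-\infty$. For $m\ge2$ in (\ref{bot}), and for $m\ge1$ in
(\ref{top}), the right side has a positive limit. If exactly $m$ roots escaped to
the corresponding end, the left side would tend to $0$. Hence $v_2,\dots,v_L$ have
finite limits. They satisfy
\begin{equation}\label{red}
\tilde Z(v_j)=(2j-L-2)\pi\quad(2\le j\le L),\qquad
\tilde Z(v)=L\theta(v)+\sum_{k\ge2}\Theta(v-v_k).
\end{equation}
By strict convexity, as in Lemma \ref{exist}, this system has only one real
solution.

The escaping root multiplies $t_1,t_2,t_3$ by $e^{-2i\la},1,e^{2i\la}$. So in the
limit $e^{\pm i\phi}$ is replaced by $-1$, and $Q$ by
$\prod_{j\ge2}\sin(u-iv_j)$. Using $Q(u+\pi)=-\eta Q(u)$, the limit of $t$ is
given by
\begin{equation}\label{tq3}
s^L\,t\,Q^+Q^-=s^LQ^2-\eta\bigl((s^+)^L(Q^+)^2+(s^-)^L(Q^-)^2\bigr).
\end{equation}

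{\it An explicit solution.} Take $Q=p_+^L-p_-^L$. It is a constant multiple of
$\prod_{j=1}^{L-1}\sin(u-i\hat v_j)$, where the $\hat v_j$ are the distinct real
numbers with
\[
\sinh\hat v_j=\frac{\sqrt3}2\cot\frac{\pi j}L .
\]
Put $\beta_k=\bigl(\sqrt2\sin(u/2+k\pi/6)\bigr)^L$. Then
\[
p_+^L=\beta_1\beta_2,\quad p_-^L=\eta\beta_4\beta_5,\quad s^L=\beta_0\beta_3,\quad
(s^+)^L=\beta_1\beta_4,\quad(s^-)^L=\eta\beta_2\beta_5 ,
\]
and
\[
Q^+=\beta_2\beta_3-\beta_0\beta_5,\qquad Q^-=\beta_0\beta_1-\eta\beta_3\beta_4 .
\]
It follows that
\[
\beta_0Q=\beta_2Q^-+\eta\beta_4Q^+,\qquad\beta_3Q=\beta_1Q^++\beta_5Q^- .
\]
The product of these two identities is (\ref{tq3}) with $s^Lt=p_+^L+p_-^L$.

This function $t$ has no pole at $\la+i\hat v_j$. As in (\ref{mult}), this means
that $e^{i\tilde Z(\hat v_j)}=\eta$, where $\tilde Z$ is now formed with the
$\hat v_k$. The function $\tilde Z$ is strictly increasing, and
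$|\tilde Z|<L\pi$. The interval $(-L\pi,L\pi)$ contains exactly $L-1$ points of
$L\pi+2\pi{\mathbb Z}$, namely those in (\ref{red}). So the $\hat v_j$, in
increasing order, solve (\ref{red}). They are therefore the limits of
$v_2,\dots,v_L$ along every sequence. This proves that $y^Lt$ tends to
(\ref{perc}).

\end{document}
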